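\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\DeclareMathOperator{\nb}{nb}
\DeclareMathOperator{\pol}{p}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sign}{sign}

\title{Almost no even-dimensional polytope is neighborly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Summary}

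A $d$-polytope is \emph{neighborly} if any $\lfloor d/2\rfloor$ of its vertices form a face. These polytopes look exceptional, and yet it has been suspected since Gale \cite{Gale} that they are common. This paper is about the enumerative form of that suspicion.

\begin{question}\label{q:main}
Fix $d\ge4$ and let $n$ grow. Are most combinatorial types of simplicial $d$-polytopes with $n$ vertices neighborly? Is this true at least on a logarithmic scale?
\end{question}

Let $\pol(n,d)$ be the number of combinatorial types of simplicial $d$-polytopes with $n$ labeled vertices, and let $\nb(n,d)$ be the number of neighborly ones. Shemer's sewing construction \cite{Shemer} showed that there are superexponentially many unlabeled neighborly polytopes. With Gale sewing, Padrol \cite{Thesis,Padrol} obtained
\[
\nb(n,d)\ge (n!)^{\lfloor d/2\rfloor-o(1)},
\]
which was more than the number of all polytopes known at the time. Padrol, Philippe and Santos \cite{PPS} later proved $\pol(n,d)\ge(n!)^{d-2-o(1)}$, with polytopes that are neighborly when $d$ is odd. In the other direction, the only published upper bound for $\nb(n,d)$ that we know of is the general one of Goodman and Pollack \cite{GP} and Alon \cite{Alon},
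\[
\nb(n,d)\le\pol(n,d)\le(n!)^{d^2+o(1)}.
\]
For simplicial spheres, Kalai conjectured that the logarithmic form of Question~\ref{q:main} has a positive answer \cite[Section~6.3]{Kalai}; see also \cite{NZ}.

\subsection{Few neighborly polytopes}

Our main result answers both parts of Question~\ref{q:main} negatively in every even dimension.

\begin{theorem}\label{thm:main}
Let $d\ge4$ be even. As $n\to\infty$,
\[
\frac{\nb(n,d)}{\pol(n,d)}\le (n!)^{-(d/2-1)+o(1)}
\qquad\text{and}\qquad
\frac{\log \nb(n,d)}{\log \pol(n,d)}\le 1-\frac{d-2}{d(d-1)}+o(1).
\]
The first inequality also holds for unlabeled combinatorial types.
\end{theorem}

It follows from two bounds, which are Theorems~\ref{thm:upper} and~\ref{thm:lower}:
\begin{equation}\label{eq:two}
\nb(n,d)\le (n!)^{\binom d2-(d/2-1)+o(1)},
\qquad
\pol(n,d)\ge (n!)^{\binom d2-o(1)}.
\end{equation}
For $d=4$ the two exponents are $5$ and $6$.

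The reason for the gap is a strong form of rigidity. Shemer \cite{Shemer} and Sturmfels \cite{Sturmfels} proved that the face lattice of an even-dimensional neighborly polytope determines its oriented matroid. In Section~\ref{sec:rigid} we show that, among neighborly polytopes, the face lattice is in turn certified by the orientations of the facets as seen from one single vertex. These orientations can be read from a vertex figure, in which every point has only $d-1$ coordinates.

To profit from the missing coordinate, one has to know in advance roughly where the facets are. Section~\ref{sec:upper} provides this information by random sampling. Section~\ref{sec:lower} constructs polytopes in which all $d$ coordinates of almost every vertex leave a trace in the face lattice.

\subsection{Many neighborly oriented matroids}

Realizability is essential for our upper bound. Padrol \cite{Thesis,Padrol} constructed $(n!)^{(d-4)/2-o(1)}$ non-realizable neighborly oriented matroids of odd rank $d+1$. In Section~\ref{sec:om} we give an explicit family of $2^{\Omega(n^{d/2-1})}$ neighborly oriented matroids of that rank. Hence, in each odd rank at least $7$, almost all neighborly oriented matroids are non-realizable.

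We do not determine the exact exponent of $\nb(n,d)$, we do not settle Question~\ref{q:main} for odd $d$, and our results leave Kalai's conjecture on spheres open.

\section{Background and notation}

Throughout, $d=2k\ge4$ is fixed and $n$ is large. Implicit constants depend only on $d$, unless we say otherwise. Vertices are labeled by $[n]=\{1,\dots,n\}$, faces are identified with their sets of labels, and the \emph{type} of a simplicial polytope is its set of facets.

If $P\subset\RR^d$ has vertices $a_1,\dots,a_n$, we put $\hat a_i=(1,a_i)\in\RR^{d+1}$. The \emph{chirotope} of $P$ is
\[
\chi_P(i_0,\dots,i_d)=\sign\det(\hat a_{i_0},\dots,\hat a_{i_d}).
\]
It is well known that a polytope, or an oriented matroid of rank $d+1$, is neighborly if and only if each circuit has exactly $k+1$ positive and $k+1$ negative elements \cite{Sturmfels}. In particular, it is in general position. By Cramer's rule, a uniform chirotope $\chi$ is therefore neighborly if and only if
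\begin{equation}\label{eq:cocycle}
\sum_{j=0}^{d+1}(-1)^j\,\chi(i_0,\dots,i_{j-1},i_{j+1},\dots,i_{d+1})=0
\qquad\text{for all distinct } i_0,\dots,i_{d+1}.
\end{equation}

For a finite set $Y$ in a real vector space of dimension $d+1$, let $\cH(Y)$ be the family of all sets $\{y\in Y: f(y)>0\}$ with $f$ a linear functional. It has $O(|Y|^{d+1})$ members, and it is determined by the oriented matroid of $Y$. We also write
\[
C(Y)=\{f: f(y)\le0\text{ for all }y\in Y\}.
\]
We use three standard results, for which \cite{Mat} is a general reference.

\begin{theorem}[Sign patterns; {\cite{Warren}, \cite[Theorem~6.2.1]{Mat}}]\label{thm:warren}
A list of $M$ real polynomials of degree at most $D$ in $N$ variables, where $M\ge N\ge2$, attains at most $(50DM/N)^N$ sign vectors in $\{-,0,+\}^M$.
\end{theorem}

\begin{theorem}[Nets; \cite{HW}]\label{thm:net}
There is a constant $c=c(d)$ with the following property. Let $\mu$ be a probability measure on $Y$, and draw $m\ge2$ independent samples from $\mu$. With probability at least $3/4$, every member of $\cH(Y)$ that contains no sample has measure at most $c\log m/m$.
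\end{theorem}

The third result is a consequence of the Upper Bound Theorem \cite{McM}: a polytope of dimension at most $d$ with at most $m$ facets has $O(m^k)$ complete flags. A pulling triangulation of it uses no new vertices, depends only on the face lattice and on an order of the vertices, and has at most as many maximal simplices as there are complete flags. We need this in the following form.

\begin{lemma}\label{lem:cones}
If $|Y|\le m$, then $C(Y)$ is a union of $O(m^k)$ cones, each generated by at most $d+1$ elements of $C(Y)$. If $C(Y)$ is pointed, one can take the cones of a pulling triangulation.
\end{lemma}

\begin{proof}
A pointed $C(Y)$ is a cone over a polytope of dimension at most $d$ with at most $m$ facets. In general, first intersect $C(Y)$ with each of the $2^{d+1}$ coordinate orthants.
\end{proof}

\section{Neighborly polytopes seen from one vertex}\label{sec:rigid}

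Equation~\eqref{eq:cocycle} says that a neighborly chirotope is a cocycle. We use it as a volume that gives every simplex the same size. Volume is used in a similar way by Sleator, Tarjan and Thurston \cite{STT} to bound the size of triangulations.

\begin{theorem}[One vertex suffices]\label{thm:rigid}
Let $P$ and $Q$ be neighborly $d$-polytopes with vertices labeled by $[n]$, and let $z\in[n]$. If $\chi_Q(z,F)=\chi_P(z,F)$ for every facet $F$ of $P$ that does not contain $z$, then $P$ and $Q$ have the same type.
\end{theorem}

\begin{proof}
Extend $\chi_P$ and $\chi_Q$ linearly to the oriented $d$-chains of the full simplex on $[n]$. By~\eqref{eq:cocycle} they vanish on boundaries, and hence on all $d$-cycles.

Orient each facet $F$ of $P$ so that $\chi_P(x,F)=1$ for all $x\notin F$. The sum $Z$ of these oriented facets is the fundamental cycle of $\partial P$. For each $x\in[n]$, the cone
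\[
x*Z=\sum_{F\not\ni x}[x,F]
\]
has boundary $Z$. Thus $x*Z-z*Z$ is a cycle, and
\[
\chi_Q(x*Z)=\chi_Q(z*Z)=\chi_P(z*Z)=\chi_P(x*Z),
\]
where the middle equality is the hypothesis. The last expression is the number of terms of $x*Z$, and each term contributes at most $1$ to the first one. Therefore $\chi_Q(x,F)=1$ for every facet $F$ of $P$ and every $x\notin F$. This means that every facet of $P$ is a facet of $Q$. A simplicial $(d-1)$-sphere cannot properly contain another one, so the types agree.
\end{proof}

\section{Few neighborly polytopes}\label{sec:upper}

Goodman and Pollack, and Alon, count sign patterns of all $\binom n{d+1}$ determinants. Theorem~\ref{thm:rigid} involves only $O(n^k)$ determinants, but which ones they are depends on the polytope. We remove this dependence by covering all types with few short lists of candidate facets.

The tools come from geometric range searching. They are random sampling as in Clarkson and Shor \cite{CS}, a variant of Matou\v sek's shallow cuttings \cite{Shallow}, and the reweighting technique of Chazelle and Welzl \cite{CW}.

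\subsection{Covering small halfspaces}

\begin{lemma}\label{lem:cover}
Let $Y$ be a set of at most $n^d$ vectors in a space of dimension $d+1$, and let $\mu$ be a probability measure on $Y$. There is a family $\cF$ of $O(n^k\log^2n)$ subsets of $Y$ such that every $V\in\cH(Y)$ is contained in some $V'\in\cF$ with
\[
\mu(V')\le O(\log n)\cdot\Big(\mu(V)+\frac1n\Big).
\]
\end{lemma}

\begin{proof}
Let $m$ be a power of $2$ with $2\le m\le n$. Call a sample of size $m$ \emph{good} if it satisfies the conclusion of Theorem~\ref{thm:net}. If $\mu(V)\le1/(2m)$, then a random sample is good and disjoint from $V$ with probability at least $1/4$. Since $|\cH(Y)|=n^{O(1)}$, there are $O(\log n)$ good samples such that every such $V\in\cH(Y)$ is disjoint from one of them.

For each of these samples $N$, decompose $C(N)$ as in Lemma~\ref{lem:cones}. For each cone, put into $\cF$ the set of all $y\in Y$ on which at least one of its generators is positive. The generators belong to $C(N)$ and $N$ is good, so this set has measure $O(\log n/m)$. If $V=\{y:f(y)>0\}$ is disjoint from $N$, then $f$ lies in one of the cones, and $V$ is contained in the corresponding set.

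Do this for all $m$, and add $Y$ itself to $\cF$. If $\mu(V)>1/4$, take $V'=Y$. Otherwise use the largest $m\le n$ with $\mu(V)\le1/(2m)$, which satisfies $1/m\le4\mu(V)+2/n$.
\end{proof}

\subsection{Candidates for the facets}

\begin{proposition}\label{prop:lists}
There is a family $\cU$ of collections of $d$-subsets of $[n]$, with
\[
|\cU|\le n^{kn}(\log n)^{O(n)}
\qquad\text{and}\qquad
|U|\le n^k(\log n)^{O(1)}\quad\text{for all }U\in\cU,
\]
such that the set of facets of every simplicial $d$-polytope on $[n]$ is contained in some $U\in\cU$.
\end{proposition}

\begin{proof}
For each type, fix a realization $P$ with vertices $a_1,\dots,a_n$ in general position. We attach to $P$ a short code from which $U$ can be computed.

\medskip\noindent\emph{Step 1: a sample.}
Apply Theorem~\ref{thm:net} to the uniform measure on the vectors $\hat a_i$. This gives a set $S\subseteq[n]$ with $d+1\le|S|=O(n/\log n)$ such that every open halfspace that avoids $\{a_i:i\in S\}$ contains at most $t=O(\log^2n)$ vertices of $P$.

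Let $Y$ be the set of facets of $\conv\{a_i:i\in S\}$. We identify $I=\{i_1,\dots,i_d\}\in Y$ with the functional
\[
y_I=\pm\det(\hat a_{i_1},\dots,\hat a_{i_d},\,\cdot\,),
\]
where the sign is chosen so that $y_I(\hat a_i)\le0$ for $i\in S$. For $j\in[n]$, let
\[
V_j=\{I\in Y: y_I(\hat a_j)>0\}\in\cH(Y).
\]
By the choice of $S$, each $I$ belongs to at most $t$ of the sets $V_j$. Hence
\begin{equation}\label{eq:load}
\sum_{j=1}^n\mu(V_j)\le t\qquad\text{for every probability measure $\mu$ on $Y$.}
\end{equation}

The \emph{frame} of $P$ is the pair $(Y,\cH(Y))$, where $Y$ is regarded only as a collection of subsets of $[n]$. It is determined by $S$, by the chirotope of $(\hat a_i)_{i\in S}$, and by the chirotope of the functionals $\det(\hat a_{i_1},\dots,\hat a_{i_d},\,\cdot\,)$ with $i_1,\dots,i_d\in S$. These two chirotopes are the signs of $n^{O(1)}$ polynomials of bounded degree in $O(n/\log n)$ variables. There are at most $2^n$ choices for $S$, so Theorem~\ref{thm:warren} shows that there are $2^{O(n)}$ frames.

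The conclusion of Lemma~\ref{lem:cover} refers only to the frame and to $\mu$. For each frame and each $\mu$, fix once and for all a family $\cF(\mu)$ and an assignment $V\mapsto V'$ as in that lemma.

\medskip\noindent\emph{Step 2: enlarging the sets $V_j$.}
Let $\pi$ be a permutation of $[n]$. Give each element of $Y$ weight $1$, and do the following for $j=1,\dots,n$. Let $\mu_j$ be the probability measure proportional to the current weights. Let $V'_{\pi(j)}\in\cF(\mu_j)$ be the set assigned to $V_{\pi(j)}$, and double the weights of its elements.

Let $\nu(I)$ be the number of indices $j$ with $I\in V'_j$. The final weight of $I$ is at most the final total weight, so
\[
2^{\nu(I)}\le|Y|\prod_{j=1}^n\big(1+\mu_j(V'_{\pi(j)})\big).
\]
By Lemma~\ref{lem:cover}, it follows that
\[
\max_{I\in Y}\nu(I)\le O(\log n)\cdot\Big(1+\sum_{j=1}^n\mu_j(V_{\pi(j)})\Big).
\]
Now let $\pi$ be uniformly random. The measure $\mu_j$ depends only on $\pi(1),\dots,\pi(j-1)$. By~\eqref{eq:load}, the expectation of $\mu_j(V_{\pi(j)})$ is at most $t/(n-j+1)$. The sum above thus has expectation $O(\log^3n)$. By Markov's inequality, at least half of all permutations satisfy
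\begin{equation}\label{eq:good}
\max_{I\in Y}\nu(I)=O(\log^4n).
\end{equation}

Consequently, for any set of types, some permutation satisfies~\eqref{eq:good} for at least half of them. There are at most $2^{n^d}$ types. Hence there is a fixed set of $n^d+1$ permutations that contains a suitable one for each type.

The \emph{code} of $P$ consists of its frame, a suitable $\pi$ from this fixed set, and the sets $V'_1,\dots,V'_n$. Given the frame and $\pi$, the measure $\mu_j$ is determined by the sets chosen before step $j$. So there are $O(n^k\log^2n)$ possibilities at each step, and the number of codes is at most $n^{kn}(\log n)^{O(n)}$.

\medskip\noindent\emph{Step 3: from the code to the candidates.}
The cone $C=C(\{\hat a_i:i\in S\})$ is pointed, and its extreme rays are spanned by the $y_I$. Take its pulling triangulation for the lexicographic order of $Y$. It is determined by the frame and has $O(n^k)$ maximal cones, which we view as $(d+1)$-subsets $\Delta\subseteq Y$. Put
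\[
K_\Delta=\bigcup_{I\in\Delta}\big(I\cup\{j\in[n]:I\in V'_j\}\big),
\]
and let $U$ consist of all $d$-subsets of all the sets $K_\Delta$. Then $U$ depends only on the code, and $|U|=O(n^k\log^{4d}n)$ by~\eqref{eq:good}.

Finally, let $F$ be a facet of $P$. Its outer functional $f\ne0$ belongs to $C$, so it is a nonnegative combination of the $y_I$ with $I$ in some $\Delta$. For $j\in F$ we have $f(\hat a_j)=0$, and hence $y_I(\hat a_j)\ge0$ for some $I\in\Delta$. If equality holds, then $j\in I$ by general position. Otherwise $I\in V_j\subseteq V'_j$. In both cases $j\in K_\Delta$, which proves that $F\in U$.
\end{proof}

\subsection{The upper bound}

\begin{theorem}\label{thm:upper}
For $d=2k\ge4$,
\[
\log\nb(n,d)\le\big(k+(d-1)(k-1)\big)\,n\log n+O(n\log\log n).
\]
\end{theorem}

\begin{proof}
Fix $U\in\cU$. By Theorem~\ref{thm:rigid}, the type of a neighborly polytope $P$ whose facets all belong to $U$ is determined by the sign vector
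\[
\big(\chi_P(n,F)\big)_{F\in U,\ n\notin F},
\]
where each $F$ is listed in increasing order.

Since $a_n$ is a vertex, the vectors $a_i-a_n$ with $i<n$ lie in an open linear halfspace. After an orientation-preserving linear map and positive rescalings, they become vectors $(1,b_i)$ with $b_i\in\RR^{d-1}$. Then $\chi_P(n,F)$ is the sign of $\det\big((1,b_i)\big)_{i\in F}$. These determinants are at most $n^k(\log n)^{O(1)}$ polynomials of degree $d-1$ in $(d-1)(n-1)$ variables. By Theorem~\ref{thm:warren}, they attain at most
\[
n^{(k-1)(d-1)n}(\log n)^{O(n)}
\]
sign vectors. It remains to multiply by $|\cU|$.
\end{proof}

\section{Many polytopes}\label{sec:lower}

We start from a small base configuration whose facets include a $k$-dimensional grid, as in a join of $k$ paths (compare \cite{NSW}). Each further vertex chooses one row of the grid in each direction, and is then placed near the common point of $d$ bundles of almost parallel facet hyperplanes. Each bundle has $n^{k-1-o(1)}$ members. Padrol, Philippe and Santos \cite{PPS} obtain their bound by sweeping one coordinate of each point across many hyperplanes. Here all $d$ coordinates are swept independently.

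\subsection{The construction}

We work in the $(d+1)$-dimensional space of polynomials
\[
f(t_1,\dots,t_k)=\alpha+\sum_{a=1}^k(\beta_at_a+\gamma_at_a^2),
\]
on which evaluation at a point of $\RR^k$ is a linear functional. All our polynomials will have $\sum_a\gamma_a>0$. After positive rescaling they are points of the $d$-dimensional affine space $\sum_a\gamma_a=1$.

Fix positive integers $L$ and $m$, and put $K=6k$ and $R=\{K^2,K^4,\dots,K^{2m}\}$. Let $G_1,\dots,G_k$ be disjoint sets of $m$ positive reals whose union is linearly independent over $\mathbb Q$. For $\rho\in R^k$ and $a\in[k]$, the set
\[
\Sigma_a(\rho)=\Big\{\sum_{b\ne a}\frac{3g_b}{2\rho_b}\ :\ g_b\in G_b\Big\}
\]
then has $m^{k-1}$ elements. Let $\eta>0$ be smaller than the distance between any two distinct elements of any one of these sets.

The last parameter is a small $\ep>0$. In this subsection and the next, limits and $O$-terms refer to $\ep\to0$ with all other parameters fixed. Only finitely many choices are made below, so one value of $\ep$ will work for all of them.

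\begin{construction}\label{con:main}\
\begin{itemize}
\item For $a\in[k]$, let $T_a$ consist of $0$, $1$ and $(k+1)L$ \emph{blocks}. Block $\ell$, for $1\le\ell\le(k+1)L$, contains
\begin{center}
\begin{tabular}{ll}
the \emph{row values} & $\ep^{2\ell}r$ and $2\ep^{2\ell}r$, for $r\in R$;\\
the \emph{separators} & $\ep^{2\ell}r/K$, for $r\in R$;\\
the \emph{small values} & $\ep^{2\ell+1}g$, for $g\in G_a$.
\end{tabular}
\end{center}
\item The \emph{base polynomials} are $(t_a-\tau)(t_a-\tau')$, for all $a$ and all consecutive $\tau<\tau'$ in $T_a$.
\item The \emph{boxes} are the $L^2$ tuples $I=(x+y,x+2y,\dots,x+ky)$ with $x,y\in[L]$. Two different boxes agree in at most one coordinate.
\item For each box $I$, choose a set of $m$ tuples $\rho\in R^k$ that uses every element of $R$ exactly once in each coordinate.
\item For each box $I$ and each of its tuples $\rho$, choose numbers $u_{a,s}\in\Sigma_a(\rho)+\eta$, for $a\in[k]$ and $s\in\{1,2\}$. Let $\psi_a$ be the quadratic polynomial with
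\[
\psi_a(0)=0,\qquad\psi_a(1)=1-\ep u_{a,1},\qquad\psi_a(2)=1-\ep u_{a,2}.
\]
Add the \emph{new polynomial}
\[
h(t)=1-\sum_{a=1}^k\psi_a\Big(\frac{t_a}{\ep^{2I_a}\rho_a}\Big).
\]
We say that $h$ \emph{owns} the row values $\ep^{2I_a}\rho_a$ and $2\ep^{2I_a}\rho_a$ of $T_a$.
\end{itemize}
\end{construction}

As $\ep\to0$, each $\psi_a$ tends to $\psi(x)=x(3-x)/2$. In particular, all quadratic coefficients of $h$ are positive. Note that $0<\psi(x)<1/(4k)$ for $0<x\le1/K$, and that $\psi(x)<0$ for $x\ge K$. Therefore the $a$-th summand in the definition of $h$ behaves as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{ll}
\hline
value of $t_a$ & $a$-th summand\\
\hline
the owned value $s\,\ep^{2I_a}\rho_a$ & $1-\ep u_{a,s}$\\
a smaller row value or separator in block $I_a$ & has a limit in $(0,\frac1{4k})$\\
a larger row value or separator in block $I_a$ & has a negative limit\\
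the small value $\ep^{2I_a+1}g$ & $\frac{3g}{2\rho_a}\ep+O(\ep^2)$\\
any value in a block $\ell>I_a$ & $O(\ep^2)$\\
any value in a block $\ell<I_a$ & tends to $-\infty$\\
\hline
\end{tabular}
\end{center}

\subsection{Reading the choices from the facets}

\begin{lemma}\label{lem:vertices}
For small $\ep$, all points of Construction~\ref{con:main} are vertices of their convex hull.
\end{lemma}

\begin{proof}
For each polynomial we give a functional that is negative on it and nonnegative on all the others. For the base polynomial $(t_a-\tau)(t_a-\tau')$, evaluate at a point with $t_a=(\tau+\tau')/2$ and all other coordinates very large. This works because $k\ge2$.

For a new polynomial $h$ with box $I$ and tuple $\rho$, let $t^*_a=\ep^{2I_a}\rho_a$ and use
\[
\Lambda(f)=f(t^*)+\tfrac12f(0).
\]
Base polynomials are nonnegative on $T_1\times\dots\times T_k$, so $\Lambda$ is nonnegative on them. Moreover $\Lambda(h)\to\frac32-k<0$. Any other new polynomial $h'$ owns at most one coordinate of $t^*$. The table gives $h'(t^*)>-\frac14$, and $h'(0)=1$, so $\Lambda(h')>0$.
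\end{proof}

A \emph{test point} of a box $I$ is a point $t$ such that each $t_a$ lies in block $I_a$ of $T_a$, and exactly one coordinate is a row value. Exactly one new polynomial with box $I$ owns this coordinate, and we call it the \emph{owner} of $t$.

Let $F_t$ be the set of base polynomials that vanish at $t$. It has two elements for each $a$, and these $d$ polynomials form a basis of the kernel of evaluation at $t$. All other base polynomials are positive at $t$.

\begin{lemma}\label{lem:test}
For small $\ep$, every new polynomial other than the owner is positive at a test point $t$. Hence, if the owner is positive at $t$, then all points outside $F_t$ lie strictly on one side of the hyperplane spanned by $F_t$. If the owner is negative at $t$, then there are points strictly on both sides.
\end{lemma}

\begin{proof}
Let $h'$ be a new polynomial other than the owner. If it has the same box, then it owns no coordinate of $t$, and $h'(t)>3/4$. If it has a different box, then at most one coordinate of $t$ lies in the corresponding block of that box. This coordinate contributes at most $1-\ep\eta$, and each of the others contributes at most $O(\ep^2)$. So $h'(t)\ge\ep\eta-O(\ep^2)>0$.
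\end{proof}

Now perturb all points slightly into general position. The convex hull becomes a simplicial polytope, and the strict conditions of Lemmas~\ref{lem:vertices} and~\ref{lem:test} are preserved. Thus, whenever the owner is nonzero at $t$, the set $F_t$ is a facet if and only if the owner is positive at $t$.

\begin{lemma}\label{lem:recover}
All choices in Construction~\ref{con:main} are determined by the set of facets that consist of base vertices only. This set is not empty.
\end{lemma}

\begin{proof}
Fix a box $I$ and $r\in R$, and let $h$ be the new polynomial with box $I$ whose tuple $\rho$ has $\rho_1=r$.

For $b\ne1$, consider the test points of $I$ in which $t_1=\ep^{2I_1}r$, the coordinate $t_b$ is a separator, and all other coordinates are small values. Their owner is $h$. By the table, $h(t)<0$ if $t_b<\ep^{2I_b}\rho_b$, and $h(t)>0$ otherwise. So the facets determine $\rho_b$.

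Once $\rho$ is known, consider the test points with $t_a=s\,\ep^{2I_a}\rho_a$ and $t_b=\ep^{2I_b+1}g_b$ for $b\ne a$. Their owner is again $h$, and
\[
h(t)=\ep\Big(u_{a,s}-\sum_{b\ne a}\frac{3g_b}{2\rho_b}\Big)+O(\ep^2).
\]
The expression in parentheses is never zero. Hence the facets tell which elements of $\Sigma_a(\rho)$ are smaller than $u_{a,s}$, and this determines $u_{a,s}$. At least one element is smaller, which proves the last claim.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm:lower}
For $d=2k\ge4$,
\[
\log\pol(n,d)\ge\big(k+d(k-1)\big)\,n\log n-O(n\log\log n).
\]
\end{theorem}

\begin{proof}
The construction has $N=L^2m$ new vertices and at most $cLm$ base vertices, where $c=5k(k+1)$. There are $(m!)^{k-1}$ choices of tuples for each box, and $m^{d(k-1)}$ choices of the numbers $u_{a,s}$ for each new vertex.

Keep the labels of the base vertices fixed, and label the new vertices in all $N!$ ways. If two of the resulting labeled types agree, then they come from the same choices, by Lemma~\ref{lem:recover}. The two labelings then differ by a combinatorial automorphism that fixes all vertices of some facet. Such an automorphism is the identity, as one sees by passing from facet to adjacent facet. So we obtain
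\[
N!\,(m!)^{(k-1)L^2}\,m^{d(k-1)N}
\]
different types.

Take $L=\lceil\log n\rceil$ and $m=\lfloor n/(L^2+cL)\rfloor$. Then there are at most $n$ vertices, $N=n-O(n/\log n)$, and $\log m=\log n-O(\log\log n)$. Stacking a vertex onto a facet shows that $\pol(n,d)$ is nondecreasing in $n$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $k+d(k-1)=\binom d2$, Theorems~\ref{thm:upper} and~\ref{thm:lower} give~\eqref{eq:two}, and hence both inequalities. An automorphism of a simplicial $d$-polytope is determined by the images of the vertices of one facet. So every unlabeled type has between $n!/n^d$ and $n!$ labelings, and forgetting the labels changes the proportion of neighborly types by a factor of at most $n^d$.
\end{proof}

\section{Many non-realizable neighborly matroids}\label{sec:om}

We finish by solving~\eqref{eq:cocycle} in many ways with a single element extension of the alternating matroid. The construction is modeled on the differences of squeezed balls \cite{Kalai} that Novik and Zheng \cite{NZ} used to build neighborly spheres.

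Order the increasing $k$-tuples from $[n]$ coordinatewise, and let $S$ be a down-set for this order. For a $d$-set $T=\{t_1<\dots<t_{2k}\}$, write $T_\odd=(t_1,t_3,\dots,t_{2k-1})$ and $T_\even=(t_2,t_4,\dots,t_{2k})$, and put
\[
\sigma_S(T)=1-2\cdot\one_S(T_\odd)+2\cdot\one_S(T_\even).
\]
Since $T_\odd\le T_\even$, this is $-1$ when $T_\odd\in S$ and $T_\even\notin S$, and it is $1$ otherwise. Let $\chi_S$ be the alternating function on $(d+1)$-tuples from $[n]\cup\{z\}$ with
\[
\chi_S(t_0,\dots,t_d)=1,\qquad\chi_S(t_1,\dots,t_d,z)=\sigma_S(\{t_1,\dots,t_d\})
\]
for increasing elements $t_i$ of $[n]$.

\begin{proposition}\label{prop:om}
The function $\chi_S$ is the chirotope of a neighborly oriented matroid.
\end{proposition}

\begin{proof}
On $[n]$ we have the alternating matroid. By a theorem of Las Vergnas \cite[Theorem~7.1.8]{OM}, a signature on its cocircuits defines a single element extension if it does so in every contraction of rank $2$.

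Contract $J=\{j_1<\dots<j_{d-1}\}$, and reorient each remaining $t\in[n]$ by $(-1)^{|\{j\in J:\,j>t\}|}$. The result is the alternating matroid of rank $2$, and the sign prescribed for the pair $(t,z)$ is $\sigma_S(J\cup\{t\})$. This is an extension provided that the sign changes at most once as $t$ increases. For $T=J\cup\{t\}$, both $T_\odd$ and $T_\even$ are nondecreasing in $t$, and
\[
T_\odd\le(j_1,j_3,\dots,j_{2k-1})\le T_\even.
\]
If the middle tuple belongs to $S$, then $T_\odd\in S$ for all $t$. If it does not, then $T_\even\notin S$ for all $t$. In either case $\sigma_S(T)$ is monotone in $t$, so $\chi_S$ is a chirotope.

Equation~\eqref{eq:cocycle} is clear for tuples without $z$. For $t_0<\dots<t_d$ and $T^i=\{t_0,\dots,t_d\}\setminus\{t_i\}$, it remains to show that $\sum_{i=0}^d(-1)^i\sigma_S(T^i)=1$. For $1\le i\le k$ we have $T^{2i-1}_\odd=T^{2i}_\odd$ and $T^{2i-2}_\even=T^{2i-1}_\even$. After these cancellations the sum equals
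\[
1-2\cdot\one_S(T^0_\odd)+2\cdot\one_S(T^d_\even).
\]
Both tuples are $(t_1,t_3,\dots,t_{2k-1})$, so the sum is $1$.
\end{proof}

\begin{theorem}\label{thm:om}
There are $2^{\Omega(n^{k-1})}$ labeled neighborly oriented matroids of rank $2k+1$ with $n$ elements. For $k\ge3$, the proportion of realizable ones is at most $2^{-\Omega(n^{k-1})}$.
\end{theorem}

\begin{proof}
There are $\binom{n-k}k$ tuples $x$ with $1\le x_1$, $x_{i}+2\le x_{i+1}$ and $x_k<n$. Hence there is a set $A$ of $\Omega(n^{k-1})$ such tuples with the same coordinate sum $c$. For $X\subseteq A$, let $S$ be the down-set formed by $X$ and all increasing tuples with sum less than $c$. For $x\in A$,
\[
\sigma_S(\{x_1,x_1+1,\dots,x_k,x_k+1\})=-1\quad\text{if and only if}\quad x\in X.
\]
So Proposition~\ref{prop:om} gives $2^{|A|}$ different neighborly oriented matroids with $n+1$ elements. By Theorem~\ref{thm:warren}, only $2^{O(n\log n)}$ oriented matroids of this rank and size are realizable.
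\end{proof}

Two questions remain. For $d=4$, the exponent of $n!$ in $\nb(n,d)$ is now known to lie between Padrol's value $2$ and our value $5$.

\begin{question}
Is $\nb(n,4)=(n!)^{2+o(1)}$?
\end{question}

In odd dimension, neighborly chirotopes are not cocycles, and the proof of Theorem~\ref{thm:rigid} does not apply.

\begin{question}
Does $\log\nb(n,d)/\log\pol(n,d)$ tend to $1$ when $d\ge5$ is odd?
\end{question}

\end{document}
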